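\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[in]{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb,array}

\newcommand{\op}{\mathcal}
\newcommand{\tensor}{\otimes}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gr}{\mathfrak{gr}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\DM}{\mathsf{FT}(H_\ast(\overline{\op{M}}))}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Massey products in $H^\ast(\op{M}_{g,n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every positive genus the moduli space $\op{M}_{g,n}$ of smooth pointed curves is not formal once $n$ exceeds an explicit linear function of $g$. The obstructions are triple Massey products involving higher genus analogs of the odd cohomology class attached to Getzler's elliptic relation.
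\end{abstract}

\section{Introduction}

Write $\op{M}_{g,n}$ for the moduli space of smooth curves of genus $g$ with $n$ marked points and $\overline{\op{M}}_{g,n}$ for its Deligne-Mumford compactification. Rationally, $\op{M}_{g,n}$ is the classifying space of the pure mapping class group. A space is called formal if its algebra of differential forms is quasi-isomorphic to its cohomology ring. Two families of moduli spaces have long been known to have this property.

\begin{theorem}\label{thm1} \cite{Bri,DGMS,GNPR} The spaces $\op{M}_{0,n}$ and $\overline{\op{M}}_{g,n}$ are formal.
\end{theorem}

The stable cohomology of $\op{M}_{g,n}$ is a polynomial ring \cite{MW,Loo}, so the limit $g\to\infty$ is formal too. This leaves the question: is $\op{M}_{g,n}$ formal in positive genus? To our knowledge no example to the contrary was known. Configuration spaces of a fixed curve need not be formal \cite{Bez}, but the Massey products responsible involve classes in $H^1$ which do not extend over the moduli space.

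Both cases of Theorem \ref{thm1} can be explained by purity of the mixed Hodge structure \cite{DupP}. Purity fails for $\op{M}_{1,4}$, whose third cohomology contains a class of weight $4$ corresponding to Getzler's relation among the boundary strata of $\overline{\op{M}}_{1,4}$ \cite{Get,Pet}. This class obstructs formality of a different structure, carried by the Feynman transform $\DM$ of \cite{GK}, which computes the homology of all the $\op{M}_{g,n}$ at once.

\begin{theorem}\label{thm2} \cite{AP,Ward} The twisted modular operad $\DM$ is not formal.
\end{theorem}

Ward \cite{Ward} makes this obstruction explicit. He uses weights to isolate the class attached to Getzler's relation in a bidegree so small that the higher operations involving it can be found by linear algebra. His operations glue curves together, and they say nothing about the cup product on an individual $\op{M}_{g,n}$. We apply the same idea to the cup product and prove:

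\begin{theorem}\label{thm3}
Suppose that $g=1$ and $n\geq 25$, or that $g\geq 2$ and $n\geq 8g+14$. Then neither $\op{M}_{g,n}$ nor any of its finite \'etale covers is formal. In particular, $\op{M}_{g,n}$ is formal for all $n$ if and only if $g=0$.
\end{theorem}

Equivalently, in this range no finite index subgroup of the pure mapping class group is formal.

The obstructions are explicit. Put $d=2g+2$. Choose a set $I$ of marked points and give each $i\in I$ a partner $i'$ among the remaining marked points. When $g\geq 2$, choose two further marked points $j,j'$. We will use the following classes on $\op{M}_{g,n}$:
\begin{equation*}
\begin{tabular}{c|c|c|c}
class & indexed by & degree & weight \\ \hline
$\gamma_A$ & $A\subset I$ with $|A|=d$ & $d-1$ & $d$ \\
$u_{A,k}$ & $A\subset I$ with $|A|=d+1$, and $k\in I\setminus A$ & $d$ & $d+2$ \\
$y=\psi_j-\psi_{j'}$ & & $2$ & $2$
\end{tabular}
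\end{equation*}
The weight of $\gamma_A$ exceeds its degree by one. In $\DM$ it is therefore represented on graphs with one edge, and it records a relation among classes supported on the boundary. For $g=1$ it has the degree and weight of Getzler's class. Let $P\to\op{M}_{g,n}$ be the $\mathbb{C}^\times$-bundle with first Chern class $y$ formed from the cotangent lines at $j$ and $j'$, and write $\int$ for integration along its fibers.

\begin{theorem}\label{main} The classes above satisfy the following.
\begin{enumerate}
\item Let $g=1$, $n\geq 25$ and $I=A_1\sqcup A_2\sqcup A_3$ with $|A_a|=4$. The Massey product $\langle\gamma_{A_1},\gamma_{A_2},\gamma_{A_3}\rangle\subset H^8(\op{M}_{1,n})$ is defined and does not contain $0$.
\item Let $g\geq 2$, $n\geq 8g+14$ and $|I|=2d+2$. Then $y\gamma_A=0$ for every $A$, and
\begin{equation}\label{rels}
\gamma_B\gamma_A=0,\qquad \sum_{i\in E}u_{E\setminus i,k}\,\gamma_{D\cup i}=0
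\end{equation}
whenever $A\cap B=\emptyset$ and whenever $I=D\sqcup E\sqcup\{k\}$ with $|D|=d-1$. There are no classes $\tilde\gamma_A\in H^d(P)$ with $\int\tilde\gamma_A=\gamma_A$ for which
\begin{equation}\label{liftedrels}
\gamma_B\tilde\gamma_A=0,\qquad \sum_{i\in E}u_{E\setminus i,k}\,\tilde\gamma_{D\cup i}=0
\end{equation}
hold for all the same indices.
\end{enumerate}
\end{theorem}

If we write Equation \ref{rels} as $R\gamma=0$, with $R$ a matrix and $\gamma$ the column of all $\gamma_A$, the second statement says that the matric Massey product $\langle R,\gamma,y\rangle$ of \cite{May} does not contain $0$.

Here is why these products are computable. A class which depends essentially on $\ell$ marked points has weight at least $\ell$. When equality holds, no room is left for the cohomology of $\op{M}_g$ in positive degree, and only symplectic invariant theory remains. The resulting complex is the Koszul complex of a Pfaffian ideal, whose homology was determined by J\'ozefiak, Pragacz and Weyman \cite{JPW}. The generators of the ideal give the classes $\gamma_A$ and their linear syzygies give the classes $u_{A,k}$. The identity which defines the ideal is the vanishing of the $(g+1)$st power of the theta class, familiar as a source of tautological relations \cite{Morita,RW}. For $g=1$ it is the Pl\"ucker relation, and the product on its Koszul homology was studied in \cite{GKR}. The passage from moduli spaces to configuration spaces follows the approach taken in genus one in \cite{Pet}.

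We do not claim that the bounds on $n$ are sharp. Our argument needs many marked points, and it does not decide whether $\op{M}_g$ itself is formal.

\tableofcontents

\section{Formality, weights and configuration spaces.}

This section collects the obstructions to formality that we use, together with a model for configuration spaces of a punctured curve. Cohomology has complex coefficients throughout; a space which is not formal over $\mathbb{C}$ is not formal over $\mathbb{Q}$ or $\mathbb{R}$. We fix $g\geq 1$, keep the notation $d=2g+2$, and write $\partial$ for differentials.

We use Deligne's splitting of the weight filtration \cite{Del} to identify the cohomology of a variety with its associated graded. This splitting is compatible with cup products and with morphisms of mixed Hodge structures.

\subsection{Obstructions to formality}
Let $a,b,c$ be cocycles of odd degree in a commutative dg algebra, and suppose that $ab$ and $bc$ are exact. The Massey product $\langle a,b,c\rangle$ is the set of classes of cocycles $sc+as'$, where $\partial s=ab$ and $\partial s'=bc$. It depends only on the classes of $a,b,c$, and it is a coset of $aH+Hc$, where $H$ is the cohomology.

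Let $X$ be a smooth variety and $P\to X$ a $\mathbb{C}^\times$-bundle with first Chern class $y$. We choose signs so that $\int\colon H^k(P)\to H^{k-1}(X)$ is a map of left $H^\ast(X)$-modules. By the Gysin sequence its image is the annihilator $\Ann(y)$.

\begin{lemma}\label{obstruction} Suppose that some finite \'etale cover of $X$ is formal. Then every Massey product $\langle a,b,c\rangle$ defined on $X$ contains $0$, and $\int\colon H^\ast(P)\to\Ann(y)$ has an $H^\ast(X)$-linear section.
\end{lemma}
\begin{proof}
Suppose first that $X$ itself is formal, and put $H=H^\ast(X)$. The first claim is standard \cite{DGMS}. For the second, choose a Sullivan algebra with quasi-isomorphisms to the de Rham algebra $\Omega$ of $X$ and to $H$ which induce the same map on cohomology. To each of these three algebras adjoin a generator $t$ of degree $1$ whose differential represents $y$. The algebra $\Omega[t]$ computes $H^\ast(P)$, and $\int$ takes the coefficient of $t$. The two quasi-isomorphisms extend, so there is an isomorphism of $H$-modules
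\begin{equation*}
H^\ast(P)\cong H^\ast(H[t])=H/yH\oplus\Ann(y)\,t
\end{equation*}
under which $\int$ is the second projection.

Now let $X'\to X$ be a formal finite cover. The trace, divided by the degree, is an $H^\ast(X)$-linear retraction of $H^\ast(X)\to H^\ast(X')$. The same holds for the induced cover of $P$, and these retractions commute with $\int$. Composing pullback, the section on $X'$ and the retraction gives a section on $X$. Likewise, an element of $\langle a,b,c\rangle$ whose pullback lies in $aH^\ast(X')+H^\ast(X')c$ lies in $aH+Hc$.
\end{proof}

The moduli spaces in Theorem \ref{thm3} are varieties, since $n>2g+2$. So Lemma \ref{obstruction} reduces Theorem \ref{thm3} to Theorem \ref{main}.

\subsection{The complex $K$}\label{secK}
Let $J$ be a finite set, whose elements we call colors. Define $\Lambda(J)$ to be the free graded commutative algebra on generators
\begin{equation*}
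\xi_a^\alpha\quad(a\in J,\ 1\leq\alpha\leq 2g),\qquad G_{ab}=G_{ba}\quad(a,b\in J),
\end{equation*}
all of degree $1$. Its differential is given by $\partial\xi_a^\alpha=0$ and
\begin{equation*}
\partial G_{ab}=\theta_{ab}:=\sum_{\alpha=1}^g\bigl(\xi_a^\alpha\xi_b^{\alpha+g}+\xi_b^\alpha\xi_a^{\alpha+g}\bigr).
\end{equation*}
The group $\Sp=\Sp_{2g}$ acts on each vector $\xi_a$ by its standard representation $V$, and it fixes the $G_{ab}$ and the $\theta_{ab}$. The multidegree of a monomial records how often each color occurs in it. The differential preserves multidegree and lowers the number $q$ of factors $G$ by one.

For a finite set $T$, let $\op{K}(T)\subset\Lambda(T)$ be the subcomplex in which every color occurs exactly once. Put $K(T)=\op{K}(T)^{\Sp}$. We write $H_q(K(T))$ for the homology with $q$ factors $G$; it lies in cohomological degree $|T|-q$. For a finite set $N$ we define the dg algebra
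\begin{equation*}
\op{K}_N=\bigoplus_{T\subset N}\op{K}(T)
\end{equation*}
to be the quotient of $\Lambda(N)$ by the monomials with a repeated color.

Suppose $T=A_1\sqcup\dots\sqcup A_r$. Replacing each element of $A_a$ by the color $a$ defines a chain map
\begin{equation*}
\sigma\colon K(T)\to\Lambda(\{1,\dots,r\})^{\Sp}.
\end{equation*}
Such substitutions respect products. The map $\sigma$ restricts to an isomorphism from the invariants of $S_{A_1}\times\dots\times S_{A_r}$ onto the part of multidegree $(|A_1|,\dots,|A_r|)$. For $f$ of this multidegree we write $f(A_1,\dots,A_r)$ for its invariant preimage, the polarization of $f$.

\subsection{Configuration spaces}\label{secF}
Fix a smooth projective curve $C$ of genus $g$ and a point $p\in C$. When $g\geq 2$ we take $C$ hyperelliptic and $p$ a Weierstrass point, so that there is a holomorphic differential $\eta$ with divisor $(2g-2)p$. Let $F_N$ be the space of injections $N\to C\setminus p$.

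The space $F_N$ is the complement in $C^N$ of the hypersurfaces $x_i=x_k$ and $x_i=p$. Their intersections $Z_\pi$ are indexed by the partitions $\pi$ of $N\sqcup\{p\}$, and $Z_\pi$ is a product of one copy of $C$ for each block not containing $p$. Let $OS_\pi$ be the top graded piece of the Orlik-Solomon algebra of the hypersurfaces containing $Z_\pi$. If $Z_\pi$ has codimension $q$, we place $OS_\pi$ in degree $q$ and weight $2q$. Then
\begin{equation*}
\op{B}_N=\bigoplus_\pi H^\ast(Z_\pi)\tensor OS_\pi
\end{equation*}
is a dg algebra graded by weight. It is generated over $H^\ast(C^N)$ by one element for each hypersurface, whose differential is the class of that hypersurface. We use the following facts; see \cite{Tot,Kriz}, and \cite{Dup} together with \cite{Mor} for arrangements of this generality.
\begin{itemize}
\item The algebra $\op{B}_N$ is the $E_2$ page of the Leray spectral sequence of $F_N\subset C^N$, and $H^\ast(\op{B}_N)=\gr^WH^\ast(F_N)$.
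\item The algebra $\op{B}_N$ is quasi-isomorphic to the de Rham algebra of $F_N$, by an equivalence which induces Deligne's splitting on cohomology.
\item The residue along a hypersurface is induced by the residue map of Orlik-Solomon algebras.
\end{itemize}

The K\"unneth formula splits $\op{B}_N$ into summands indexed by pairs $(\pi,\epsilon)$, where $\epsilon$ assigns a degree $0$, $1$ or $2$ to each block not containing $p$. The \emph{support} of a summand is the set of $i\in N$ which do not form a singleton block with $\epsilon=0$.

A block of size $s$ not containing $p$ contributes $2(s-1)+\epsilon$ to the weight. The block of $p$ contributes $2$ for each element of $N$ in it. So the weight of a summand is at least the size of its support. Equality holds exactly when the support is a union of singleton blocks with $\epsilon=1$ and blocks $\{i,k\}\subset N$ with $\epsilon=0$. We call these summands \emph{minimal}.

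\begin{lemma}\label{quotient} The summands which are not minimal span a dg ideal of $\op{B}_N$, and the quotient is $\op{K}_N$.
\end{lemma}
\begin{proof}
The differential preserves weight and does not enlarge supports. Under products weights add, while the support of a product lies in the union of the supports. This gives the first claim, and shows that in the quotient a product vanishes if the supports of its factors meet.

Identify $\xi_i^1,\dots,\xi_i^{2g}$ with a symplectic basis of $H^1(C)$ in the $i$th factor, and $G_{ik}$ with the generator for $x_i=x_k$. The minimal summands with support $T$ then add up to $\op{K}(T)$. For a suitable sign of the symplectic form, the class of $x_i=x_k$ is $\theta_{ik}$ plus the point classes in the factors $i$ and $k$. The latter are not minimal.
\end{proof}

We thus have a ring homomorphism $e\colon H^\ast(F_N)\to H^\ast(\op{K}_N)$.

\begin{definition} For $\beta\in H^\ast(F_N)$ and $T\subset N$, we let $\beta_T\in H_\ast(K(T))$ be the $\Sp$-invariant part of the component of $e(\beta)$ with support $T$.
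\end{definition}

\subsection{Residues}
Fix $j\in N$. The space $F_N$ is obtained from $F_{N\setminus j}\times C$ by removing disjoint sections, one for each $x\in(N\setminus j)\sqcup\{p\}$. Each section has a residue map
\begin{equation*}
\Res_x\colon H^k(F_N)\to H^{k-1}(F_{N\setminus j}),
\end{equation*}
which we normalize to be a map of left $H^\ast(F_{N\setminus j})$-modules.

\begin{lemma}\label{reslem} Let $\beta\in H^\ast(F_N)$.
\begin{enumerate}
\item The sum of $\Res_x\beta$ over all $x\in(N\setminus j)\sqcup\{p\}$ is zero.
\item Suppose $A\subset N\setminus j$ and $x\in N\setminus(A\cup j)$. If $\beta_{A\cup\{x,j\}}=0$ then $(\Res_x\beta)_A=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Gysin sequence, the pushforwards of the residues to $F_{N\setminus j}\times C$ add up to zero. Integrating over $C$ gives (1).

For (2), note that $\Res_x$ kills the summand $(\pi,\epsilon)$ unless $x$ and $j$ lie in one block, and in that case it deletes $j$ from this block. The point $x$ remains in the support unless the block is $\{x,j\}$ and has $\epsilon=0$. So only minimal summands with support $A\cup\{x,j\}$ contribute to $(\Res_x\beta)_A$. On these the residue is the chain map $\op{K}(A\cup\{x,j\})\to\op{K}(A)$ which takes the coefficient of $G_{xj}$.
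\end{proof}

\section{Analysis of the complex $K$}

\subsection{The homology of $K$}
Let $U$ be a vector space. By the fundamental theorems of invariant theory, $\Sym(V\tensor U)^{\Sp}$ is the quotient of $\Sym(\wedge^2U)$ by the Pfaffians of size $d$. Take for $U$ the vector space with basis $T$. The multilinear part of the Koszul complex $\Sym(V\tensor U)^{\Sp}\tensor\wedge^\ast(\wedge^2U)$ is then $K(T)$, tensored with the sign representation of $S_T$. So the minimal free resolution of the Pfaffian ideal gives the following; see also \cite[Section 6.4]{Wey} and \cite{SSW}.

\begin{theorem}\label{jpw} \cite{JPW} The $S_T$-module $H_q(K(T))$ contains one copy of the irreducible representation $V_\lambda$ for each partition $\lambda$ of $|T|$ whose Frobenius notation has the form
\begin{equation*}
\lambda=(a_1+2g+1,\dots,a_r+2g+1\mid a_1,\dots,a_r),\qquad a_1>\dots>a_r\geq 0,\qquad \sum_i(a_i+1)=q,
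\end{equation*}
and nothing else.
\end{theorem}

For $1\leq q\leq 3$ the non-zero groups are therefore:
\begin{equation}\label{table}
\begin{tabular}{c|c|c|c|c}
$q$ & $1$ & $2$ & $3$ & $3$\\ \hline
$|T|$ & $d$ & $d+2$ & $d+4$ & $2d+2$\\ \hline
$H_q(K(T))$ & $V_{d}$ & $V_{d+1,1}$ & $V_{d+2,1,1}$ & $V_{d+1,d+1}$
\end{tabular}
\end{equation}
Here $V_d$ is the trivial representation.

\subsection{Cycles and relations}
The element $\theta_{aa}^g$ is a non-zero multiple of $\xi_a^1\cdots\xi_a^{2g}$. Hence
\begin{equation}\label{thetarel}
\theta_{aa}^g\theta_{ab}=0\qquad\text{for all colors }a,b,
\end{equation}
including $b=a$. It follows that
\begin{equation*}
\Gamma_a=G_{aa}\theta_{aa}^g\qquad\text{and}\qquad \Upsilon=G_{11}G_{12}\theta_{11}^g
\end{equation*}
are cycles. Polarizing, we obtain classes $\Gamma(A)\in H_1(K(A))$ for $|A|=d$, and $\Upsilon(A,k)\in H_2(K(A\cup k))$ for $|A|=d+1$ and $k\notin A$.

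\begin{lemma}\label{algebra} In the following statements, sets denoted by different letters are disjoint and do not contain $k$.
\begin{enumerate}
\item If $|A|=d+1$ and $|B|=d$ then $\Upsilon(A,k)\Gamma(B)\neq 0$. In particular $\Gamma(B)$ spans $H_1(K(B))$.
\item If $|S|=d+2$ and $|B|=d$ then multiplication by $\Gamma(B)$ is injective on $H_2(K(S))$.
\item If $|A|=|B|=d$ then $\Gamma(B)\Gamma(A)=0$.
\item If $|D|=d-1$ and $|E|=d+2$ then $\sum_{i\in E}\Upsilon(E\setminus i,k)\,\Gamma(D\cup i)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), give $A$ the color $1$ and $B\cup k$ the color $2$. Then $\sigma$ sends the product to
\begin{equation*}
\Upsilon\,\Gamma_2=G_{11}G_{12}G_{22}\,\theta_{11}^g\theta_{22}^g\neq 0.
\end{equation*}
This element contains all three generators $G$ of $\Lambda(\{1,2\})$, so it is not a boundary. The second claim of (1) now follows from Equation \ref{table}.

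The map in (2) is $S_S$-equivariant. It is non-zero by (1), and its source is irreducible by Equation \ref{table}.

The product in (3) lies in $H_2(K(A\cup B))$, which vanishes because $2d\neq d+2$.

The sum in (4) lies in $H_3(K(D\cup E\cup k))=V_{d+1,d+1}$ and is invariant under $S_E$. By the branching rule, $V_\lambda$ has a non-zero vector invariant under a subgroup $S_{d+2}$ only if $\lambda_1\geq d+2$.
\end{proof}

\begin{lemma}\label{kill} Let $|A|=d$, and let $j,z$ be two further elements. Then $\Gamma(A)\theta_{jz}$ is the boundary of an element of $K(A\cup\{j,z\})$ in which no generator $G$ has index $z$.
\end{lemma}
\begin{proof}
Give $A,j,z$ the colors $1,2,3$. The cycle in question is $S_A$-invariant, so it suffices to treat its image $\Gamma_1\theta_{23}$. In the identity $\theta_{11}^g\theta_{13}=0$ replace $\xi_1$ by $\xi_1+t\xi_2$. The coefficient of $t$ gives
\begin{equation*}
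\theta_{11}^g\theta_{23}+2g\,\theta_{11}^{g-1}\theta_{12}\theta_{13}=0.
\end{equation*}
Together with Equation \ref{thetarel}, this yields
\begin{equation*}
\partial\bigl(2g\,G_{11}G_{12}\theta_{11}^{g-1}\theta_{13}\bigr)=-2g\,G_{11}\theta_{11}^{g-1}\theta_{12}\theta_{13}=\Gamma_1\theta_{23}.\qedhere
\end{equation*}
\end{proof}

\subsection{A triple product in genus one}

\begin{lemma}\label{triple} Let $g=1$. Suppose $s,s'\in\Lambda(\{1,2,3\})^{\Sp}$ have degree $5$, have multidegrees $(4,4,0)$ and $(0,4,4)$, and satisfy $\partial s=\Gamma_1\Gamma_2$ and $\partial s'=\Gamma_2\Gamma_3$. Then $s\Gamma_3+\Gamma_1s'$ is not a boundary.
\end{lemma}
\begin{proof}
The element $s$ has $q=3$, so it is a multiple of $G_{11}G_{22}G_{12}\theta_{12}$. Expanding $\theta_{12}=\xi_1^1\xi_2^2+\xi_2^1\xi_1^2$ gives $\theta_{12}^2=-\frac12\theta_{11}\theta_{22}$. Using Equation \ref{thetarel} we find $s=-2G_{11}G_{22}G_{12}\theta_{12}$, and similarly for $s'$. Thus
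\begin{equation*}
m:=s\Gamma_3+\Gamma_1s'=2\,G_{11}G_{22}G_{33}\bigl(G_{12}\theta_{12}\theta_{33}-G_{23}\theta_{11}\theta_{23}\bigr).
\end{equation*}

We multiply $m$ by a cycle of complementary multidegree. For commuting variables $t_1,t_2,t_3$, the element
\begin{equation*}
\Bigl(\sum_{a,b}t_at_bG_{ab}\Bigr)\Bigl(\sum_at_aG_{a1}\Bigr)\Bigl(\sum_{a,b}t_at_b\theta_{ab}\Bigr)
\end{equation*}
is obtained from $\Upsilon$ by a linear substitution of colors, so it is a cycle. Let $w$ be its coefficient of $t_1t_2^2t_3^2$. The two terms of $w$ involving $G_{12}G_{13}\theta_{23}$ cancel, and modulo $G_{11},G_{22},G_{33}$ we are left with
\begin{equation*}
w\equiv 4\,G_{23}\bigl(G_{13}\theta_{12}+G_{12}\theta_{13}\bigr).
\end{equation*}
Therefore
\begin{equation*}
mw=-4\,G_{11}G_{22}G_{33}G_{12}G_{23}G_{13}\,\theta_{11}\theta_{22}\theta_{33}\neq 0.
\end{equation*}
This element contains all six generators $G$, so it is not a boundary. Hence neither is $m$.
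\end{proof}

\section{Construction of the Massey products}

We now realize the homology of $K$ inside the cohomology of moduli spaces, and then test the resulting Massey products on $F_N$.

Put $M=\op{M}_g$ if $g\geq 2$ and $M=\op{M}_{1,1}$ if $g=1$, and let $\op{C}\to M$ be the universal curve. For a finite set $N$, let $X_N\subset\op{C}^N$ be the complement of the diagonals in the fiber power. If $g\geq 2$ then $X_N=\op{M}_{g,N}$. If $g=1$ then $X_N$ contains $\op{M}_{1,N\sqcup\{0\}}$ as an open subset, where the point $0$ is the origin. The curve of Section \ref{secF} gives a map $F_N\to X_N$, which for $g=1$ lands in this open subset. We usually omit pullbacks from the notation.

\subsection{Classes of lowest weight}
Let $T$ be a finite set and $T'=\{i':i\in T\}$ a disjoint copy. A class on $X_{T\sqcup T'}$ is \emph{alternating} if each transposition $(i\,i')$ acts on it by $-1$. A \emph{transversal} is a subset of $T\sqcup T'$ containing exactly one element of each pair $\{i,i'\}$.

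\begin{lemma}\label{lowest} Let $\ell=|T|$. Then $W_{\ell-1}H^\ast(X_{T\sqcup T'})^{\alt}=0$, and $\beta\mapsto\beta_T$ is an isomorphism
\begin{equation*}
W_\ell H^\ast(X_{T\sqcup T'})^{\alt}\cong H_\ast(K(T)).
\end{equation*}
For $\beta$ in the source, $e(\beta)$ is the alternating sum of the copies of $\beta_T$ on all transversals.

The same holds if one pair $z,z'$ is allowed to collide with all the points, provided that the generators $G$ with index $z$ are omitted from $K(T)$.
\end{lemma}
\begin{proof}
The Leray spectral sequence of $X_{T\sqcup T'}\subset\op{C}^{T\sqcup T'}$ is the relative form of the one in \cite{Tot}. It has
\begin{equation*}
E_2^{k,q}=\bigoplus_\pi H^k(\op{C}^\pi)\tensor OS_\pi,
\end{equation*}
where $\pi$ runs over the partitions of $T\sqcup T'$ with $2\ell-q$ blocks. It is a spectral sequence of mixed Hodge structures \cite{Sai}, and it is equivariant for permutations of the points. For the stack $M$ one may add a level structure and take invariants. Restriction to $F_{T\sqcup T'}$ maps $E_2$ to $\op{B}_{T\sqcup T'}$.

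Let $\mathbb{H}^0,\mathbb{H}^1,\mathbb{H}^2$ be the local systems on $M$ formed by the cohomology of the fibers of $\op{C}$. The relative K\"unneth projectors of $\op{C}\to M$ are algebraic \cite[Section 2.3]{PTY}. They give a decomposition of mixed Hodge structures
\begin{equation*}
H^k(\op{C}^\pi)=\bigoplus_{\epsilon}H^{k-|\epsilon|}\Bigl(M,\bigotimes_{b\in\pi}\mathbb{H}^{\epsilon(b)}\Bigr),
\end{equation*}
which is natural in the set of blocks. A summand with $\epsilon(b)=0$ is pulled back along the map forgetting $b$. So $E_2$ has summands indexed by $(\pi,\epsilon)$, and we define their supports as in Section \ref{secF}.

Since $\op{C}^\pi$ is smooth, a summand of $E_2^{k,q}$ has weights at least $k+2q$. By the count in Section \ref{secF}, this number is at least the size of the support. Equality requires that $(\pi,\epsilon)$ be minimal and that $k=|\epsilon|$. In that case the summand is a space of monodromy invariants. The monodromy is Zariski dense in $\Sp$, so the summands of this kind with a given support $S$ add up to $K(S)$.

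If the support of a summand misses both $i$ and $i'$, then $(i\,i')$ acts trivially on it. So only supports meeting all $\ell$ pairs contribute to $E_2^{\alt}$. We conclude that $W_{\ell-1}E_2^{\alt}=0$, and that $W_\ell E_2^{\alt}$ is the alternating part of $\bigoplus_SK(S)$, where $S$ runs over the transversals. Projection to $S=T$ identifies this with $K(T)$. The projection factors through $\op{B}_{T\sqcup T'}\to\op{K}_{T\sqcup T'}$, so it is an isomorphism of complexes.

Taking $W_\ell$ and taking alternating parts are exact functors. The resulting spectral sequence is concentrated on the line $k+2q=\ell$, and its $r$th differential changes $k+2q$ by $2-r$. So it degenerates at $E_3$, which proves the first two claims.

For the last claim, replace the configuration spaces of $T\sqcup T'$ by the products of the configuration spaces of the other points with $\op{C}^2$ or $C^2$. The only change in the argument is that $z$ and $z'$ form singleton blocks in every $\pi$.
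\end{proof}

\begin{definition} For $f\in H_\ast(K(T))$, let $[f]$ be the corresponding class of Lemma \ref{lowest}, pulled back to any $X_N$ with $N\supset T\sqcup T'$. The classes of the introduction are
\begin{equation*}
\gamma_A=[\Gamma(A)]\qquad\text{and}\qquad u_{A,k}=[\Upsilon(A,k)].
\end{equation*}
\end{definition}

\begin{corollary}\label{mult} Let $f\in H_\ast(K(T))$.
\begin{enumerate}
\item If $f_1\in H_\ast(K(T_1))$ and $T_1$ is disjoint from $T$, then $[f][f_1]=[ff_1]$. In particular Equation \ref{rels} holds.
\item If $\beta\in H^\ast(F_N)$, and $S\subset N$ contains $T$ and is disjoint from $T'$, then $([f]\beta)_S=f\cdot\beta_{S\setminus T}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The class $e([f])$ is $\Sp$-invariant and is supported on the transversals of $T\sqcup T'$. The only one of these contained in $S$ is $T$. Since $e$ is a ring homomorphism, this gives (2).

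The product $[f][f_1]$ is alternating and lies in $W_{|T|+|T_1|}$. By (2) its component on $T\cup T_1$ is $ff_1$, so it equals $[ff_1]$. Equation \ref{rels} now follows from parts (3) and (4) of Lemma \ref{algebra}.
\end{proof}

\begin{lemma}\label{ykills} If $g\geq 2$ then $y\gamma_A=0$.
\end{lemma}
\begin{proof}
Let $X=X_{T\sqcup T'}$ with $T=A\cup j$. On $X\times_M\op{C}^2$ call the two extra points $z,z'$, and consider the sum of diagonal classes
\begin{equation*}
\delta=\Delta_{jz}-\Delta_{j'z}-\Delta_{jz'}+\Delta_{j'z'}.
\end{equation*}
The class $\gamma_A\delta$ is alternating in $d+2$ pairs and lies in $W_{d+2}$. Its component on $A\cup\{j,z\}$ is $\Gamma(A)\theta_{jz}$. By Lemma \ref{kill} and the last part of Lemma \ref{lowest}, we have $\gamma_A\delta=0$.

Restrict this equation to the section on which $z$ equals a marked point in $A$. There $\Delta_{jz}$ and $\Delta_{j'z}$ vanish, so $\gamma_A(\Delta_{jz'}-\Delta_{j'z'})=0$ on $X\times_M\op{C}$. Multiply by the relative canonical class at $z'$ and integrate over $z'$. The result is $\gamma_A(\psi_j-\psi_{j'})=0$.
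\end{proof}

\subsection{Genus one}
Let $g=1$ and $n\geq 25$. Write the set of markings as $N\sqcup\{0\}$, and choose $I\sqcup I'\subset N$ with $I=A_1\sqcup A_2\sqcup A_3$ and $|A_a|=4$. By Corollary \ref{mult}, the Massey product $\langle\gamma_{A_1},\gamma_{A_2},\gamma_{A_3}\rangle$ is defined on $\op{M}_{1,n}$.

Suppose that it contains $0$. Then so does the Massey product of the restricted classes on $F_N$, and hence in the model $\op{B}_N$. Apply the maps of dg algebras $\op{B}_N\to\op{K}_N\to\op{K}_I$, the second of which kills the generators with an index outside $I$. They send $\gamma_{A_a}$ to $\Gamma(A_a)$. So there are $s,s'\in\op{K}_I$ of degree $5$ with
\begin{equation*}
\partial s=\Gamma(A_1)\Gamma(A_2),\qquad\partial s'=\Gamma(A_2)\Gamma(A_3),
\end{equation*}
for which $s\Gamma(A_3)+\Gamma(A_1)s'$ is a boundary.

Take the $\Sp$-invariant part of the component with support $I$. This allows us to assume that $s\in K(A_1\cup A_2)$ and $s'\in K(A_2\cup A_3)$. Applying $\sigma$ now contradicts Lemma \ref{triple}. This proves part (1) of Theorem \ref{main}.

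\subsection{Higher genus}
Let $g\geq 2$, and let $N$ be the set of markings. Since $|N|\geq 8g+14=4d+6$, we may choose $I\sqcup I'\sqcup\{j,j'\}\subset N$ with $|I|=2d+2$. The relations asserted in part (2) of Theorem \ref{main} hold by Corollary \ref{mult} and Lemma \ref{ykills}. Suppose, for a contradiction, that there are classes $\tilde\gamma_A\in H^d(P)$ with $\int\tilde\gamma_A=\gamma_A$ which satisfy Equation \ref{liftedrels}.

The differential $\eta$ has no zeros on $C\setminus p$. So $\eta(x_j)/\eta(x_{j'})$ is a section of $P$ over $F_N$. Let $\mu_A\in H^d(F_N)$ be the pullback of $\tilde\gamma_A$ along this section. Then
\begin{equation}\label{murels}
\gamma_B\mu_A=0,\qquad\sum_{i\in E}u_{E\setminus i,k}\,\mu_{D\cup i}=0
\end{equation}
for all the indices in Equation \ref{rels}. For $x\in N\setminus j$ define
\begin{equation*}
c(x,A)=(\Res_x\mu_A)_A\in H_1(K(A))=\mathbb{C}\cdot\Gamma(A).
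\end{equation*}

\begin{lemma}\label{sum} For every $A$ we have $\sum_{x\in N\setminus j}c(x,A)=\pm(2g-2)\Gamma(A)$.
\end{lemma}
\begin{proof}
Add to $F_N$ the divisor $x_j=p$, which is a copy of $F_{N\setminus j}$. The map to $\op{M}_{g,N}$ extends over this divisor, and the section $\eta(x_j)/\eta(x_{j'})$ of the line bundle underlying $P$ vanishes along it to order $2g-2$. So the section maps the boundary of a tubular neighborhood of the divisor to the restriction of $P$, with degree $2g-2$ on each fiber.

The residue is integration along the fibers of this boundary. Hence $\Res_p\mu_A$ is $\pm(2g-2)$ times the restriction of $\int\tilde\gamma_A=\gamma_A$ to the divisor. The class $\gamma_A$ does not depend on the point $j$, so $(\Res_p\mu_A)_A=\pm(2g-2)\Gamma(A)$. Now apply part (1) of Lemma \ref{reslem}.
\end{proof}

We complete the argument by showing that every $c(x,A)$ vanishes. There are two cases, one for each kind of relation in Equation \ref{murels}.

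\medskip
{\bf Case 1: $x\notin A$.} The set $I\setminus A$ has $d+2$ elements, so it contains a subset $B$ of size $d$ with $x\notin B\sqcup B'$. Take the component of $\gamma_B\mu_A=0$ on $B\cup A\cup\{x,j\}$. By part (2) of Corollary \ref{mult},
\begin{equation*}
\Gamma(B)\cdot(\mu_A)_{A\cup\{x,j\}}=0.
\end{equation*}
The second factor has degree $d$ and a support of size $d+2$, so it lies in $H_2(K(A\cup\{x,j\}))$. By part (2) of Lemma \ref{algebra} it is zero. Part (2) of Lemma \ref{reslem} then gives $c(x,A)=0$.

\medskip
{\bf Case 2: $x\in A$.} Put $D=A\setminus x$, choose $k\in I\setminus A$, and put $E=I\setminus(D\cup k)$. Then $x\in E$. The classes $u_{E\setminus i,k}$ are pulled back from $F_{N\setminus j}$, so applying $\Res_x$ to the second relation in Equation \ref{murels} gives
\begin{equation*}
\sum_{i\in E}u_{E\setminus i,k}\,\Res_x\mu_{D\cup i}=0.
\end{equation*}
Take the component on $I$. By part (2) of Corollary \ref{mult},
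\begin{equation*}
\sum_{i\in E}\Upsilon(E\setminus i,k)\,c(x,D\cup i)=0.
\end{equation*}
If $i\neq x$ then $x\notin D\cup i$, and the corresponding term vanishes by Case 1. We are left with $\Upsilon(E\setminus x,k)\,c(x,A)=0$. Since $c(x,A)$ is a multiple of $\Gamma(A)$, part (1) of Lemma \ref{algebra} gives $c(x,A)=0$.

\medskip
As $2g-2\neq 0$, the two cases contradict Lemma \ref{sum}. This proves part (2) of Theorem \ref{main}.

An $H^\ast(\op{M}_{g,n})$-linear section of $\int$ would send the $\gamma_A$ to classes satisfying Equation \ref{liftedrels}, so no such section exists. With Lemma \ref{obstruction} and the genus one case, we have established Theorem \ref{thm3}:

\begin{theorem}
If $g=1$ and $n\geq 25$, or if $g\geq 2$ and $n\geq 8g+14$, then no finite \'etale cover of $\op{M}_{g,n}$ is formal.
\end{theorem}

\end{document}
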